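\documentclass[11pt,letterpaper]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{algorithm,algorithmic}
\usepackage{hyperref}

\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]

\newcommand{\E}{\mathbb{E}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\one}{\mathbf{1}}

\title{Online Matching with General Vertex Arrivals: \\ A $0.51$-Competitive Algorithm via Lookahead Water Levels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Wang and Wong (ICALP 2015) introduced online matching with \emph{general vertex arrivals}.
All vertices of an arbitrary graph arrive online, and an edge can be chosen only when its later endpoint arrives.
They gave a $0.526$-competitive fractional algorithm, which Tang (2026) proved optimal.
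For integral matching, Gamlath, Kapralov, Maggiori, Svensson, and Wajc (FOCS 2019) showed that randomization beats the greedy ratio of $\frac12$ by a small unspecified constant.
To our knowledge, no explicit ratio above $\frac12$ has been established, even on bipartite graphs.

We give a randomized integral algorithm that is $0.51$-competitive on general graphs.
This recovers more than a third of the gap between greedy and the fractional optimum.
The algorithm, called Lookahead Ranking, builds on the lookahead water levels that Huang, Tang, Wu, and Zhang (FOCS 2020) introduced for fully online matching.
Each arriving vertex ranks its neighbors at random, using a distribution that balances the water levels produced by that same distribution.
The analysis controls positive correlations among the neighbors through marginal ranks, and all its numerical inequalities can be checked by hand.
\end{abstract}

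\section{Introduction}
\label{sec:introduction}

The study of online matching began with the bipartite model of Karp, Vazirani, and Vazirani~\cite{KVV90}.
One side of the graph is known in advance.
The vertices on the other side arrive one by one, and each must be matched on arrival or not at all.
A greedy algorithm finds at least half of a maximum matching, and no deterministic integral algorithm can guarantee more.
Two algorithms reach the optimal ratio of $1-\frac1e$.
Ranking~\cite{KVV90} is randomized and integral, and prefers neighbors according to a random order.
Water-filling~\cite{KP00} is deterministic and fractional, and prefers the least matched neighbors.
In this model, therefore, integrality costs nothing once randomization is allowed.

\paragraph{General Vertex Arrivals.}
In many markets no participant is known in advance, and there need not be two sides.
Think of a game server that either pairs a new player with a compatible waiting player or adds the new player to the waiting pool.
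Wang and Wong~\cite{WW15} formalized this setting as the \emph{general vertex arrival} model.
Each vertex arrives with its edges to earlier vertices.
It may be matched immediately to a free neighbor, and otherwise it can be matched only if a later neighbor chooses it.

The fractional problem in this model is now understood.
Wang and Wong~\cite{WW15} gave a $0.526$-competitive variant of Water-filling, and Tang~\cite{Tang26} recently proved a matching upper bound.
Much less is known about the integral problem.
Gamlath et al.~\cite{GKMSW19} rounded a variant of the Wang--Wong solution and obtained a ratio of $\frac12+\varepsilon$ for a small unspecified constant $\varepsilon>0$.
To our knowledge this is still the best guarantee, even when the graph is bipartite.

\subsection{Our Contributions}

We ask how much of the fractional advantage survives integrality.
\emph{Can an integral algorithm recover a substantial part of the gap between $0.5$ and $0.526$?}
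We show that it can.

\begin{theorem}
\label{thm:main}
There is a randomized integral algorithm that is $0.51$-competitive for online matching with general vertex arrivals on general graphs.
The guarantee holds even against the maximum fractional matching.
\end{theorem}

We do not determine the optimal integral ratio, which now lies between $0.51$ and approximately $0.526$.
The theorem concerns the competitive ratio only.
Our algorithm uses exact probabilities and a fixed point, and we make no claim about its running time.

\paragraph{The Obstacle.}
The \emph{water level} of a vertex in a randomized algorithm is the probability that it is matched.
To beat $\frac12$, the fractional algorithm must match an arriving vertex by more than the remaining capacity of any single neighbor.
For example, it may ask for a match with probability $0.54$ when each of many neighbors is free with probability $0.46$.
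This is easy if the neighbors are independent.
It is impossible if they are all free or all matched together.
In a general graph, positive correlations arise already from matching one edge at random.

\paragraph{Lookahead Ranking.}
We do not round a fractional solution that is fixed beforehand.
Instead, we use an idea from the Balanced Ranking algorithm of Huang, Tang, Wu, and Zhang~\cite{HTWZ20}.
That algorithm corrects random ranks by the water levels that will result \emph{after} the current decision, which its authors call lookahead water levels.
We adapt this idea as follows.

\begin{itemize}
    \item \textbf{Lookahead Ranking:~}
    An arriving vertex $u$ gives a weight to each neighbor and to the option of staying free.
    It draws exponential ranks with these weights as rates, and takes the available option of smallest rank.
    The weights form a fixed point: an option gets positive weight only if its deficit, computed from the lookahead water levels, is the largest.
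\end{itemize}

If staying free gets positive weight, then $u$ is matched with exactly the probability that the fractional analysis asks for.
The difficult case is when $u$ accepts every free neighbor and still falls short.

\paragraph{Marginal Ranks and Reserves.}
In the difficult case, the neighbors share all of the weight.
We show that weight makes a vertex less correlated with the others.
Each time a free vertex $v$ receives weight, it has a chance of being matched, and this event changes the status of at most one other vertex at any later time.
We record this effect in a number $m_v\in[1,2]$, called the \emph{maturity} of $v$, which bounds its marginal rank.
Our main lemma (Lemma~\ref{lem:capacity}) states that in the difficult case
\[
    \Pr[\text{$u$ is matched}] \;\ge\; \sum_v \lambda_v\, m'_v\, p'_v ~.
\]
Here $\lambda_v$ is the weight of $v$, and $m'_v$ and $p'_v$ are its maturity and its probability of being free \emph{after} the decision of $u$.
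Looking ahead is essential.
With the current values in place of $m'_v$ and $p'_v$, the inequality fails already for a single mature neighbor.

Mature neighbors can thus supply the required probability.
To cover the shortfall caused by immature ones, every vertex sets aside a probability of $0.015$ on arrival and releases it as it matures.

\subsection{Other Related Works}

The closest works are those of Wang and Wong~\cite{WW15} and Gamlath et al.~\cite{GKMSW19}.
Our dual update follows Wang and Wong: raise all neighbors to a common threshold, and give the complementary amount to the new vertex.
Gamlath et al.\ also choose sampling probabilities from the unconditional probabilities of being free, and they also limit correlations by tracing the influence of single random choices.
Our additions are the maturity bound, Lemma~\ref{lem:capacity}, and the reserve.
Upper bounds for the model before~\cite{Tang26} appear in~\cite{BST17,TZ24}.
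See~\cite{BGPZ26} for recent results on forests.
Under edge arrivals, no algorithm beats $\frac12$ by a constant~\cite{GKMSW19}.

In fully online matching~\cite{HKTWZZ18,HPTTWZ19,HTWZ20}, a vertex may postpone its decision until all its neighbors have arrived, so those guarantees do not carry over to our model.
We borrow marginal ranks and the alternating path property from that line of work.
The plan of relating marginal ranks to water levels is from~\cite{HTWZ20}.
The primal dual view of Ranking is due to Devanur, Jain, and Kleinberg~\cite{DJK13}.

Our random orders are those of Luce~\cite{Luce59} and Plackett~\cite{Plackett75}.
Weighted sampling among free vertices~\cite{GHHNYZ21} and exponential clocks~\cite{HPYZ26} have been used for correlated selection in one-sided models.
We refer to~\cite{HTW24} for a survey.

\section{Preliminaries}
\label{sec:preliminaries}

\paragraph{Model.}
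An adversary fixes a finite graph $G=(V,E)$ and an order of its vertices.
It knows the algorithm but not its random bits.
When $u$ arrives, the algorithm learns the set $N(u)$ of its \emph{earlier} neighbors.
It either matches $u$ irrevocably to a free vertex of $N(u)$ or leaves $u$ free.
Here a vertex is \emph{free} if it has arrived and is unmatched.
An algorithm is $\Gamma$-competitive if the expected size of its matching $M$ is at least $\Gamma$ times the size of a maximum matching, on every instance.

We write $A+v$ and $A-v$ for $A\cup\{v\}$ and $A\setminus\{v\}$, and $\triangle$ for symmetric difference.

\paragraph{Matching LP.}
The fractional matching LP and its dual are:
\begin{align*}
\max: \quad & \textstyle \sum_{(u,v)\in E} x_{uv} && & \min: \quad & \textstyle\sum_{u \in V} \alpha_u\\
\text{s.t.} \quad & \textstyle \sum_{v:(u,v)\in E} x_{uv} \leq 1 && \forall u\in V \qquad & \text{s.t.} \quad & \alpha_u + \alpha_v \geq 1 && \forall (u,v)\in E \\
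& x_{uv} \geq 0 && \forall (u,v)\in E & & \alpha_u \geq 0 && \forall u \in V
\end{align*}
Throughout, $x_{uv}$ is the probability that the algorithm matches $(u,v)$, so that $\E|M|=\sum x_{uv}$.

\paragraph{Online Primal Dual Framework.}
Our dual variables are deterministic, although the matching is random.
The following standard lemma is weak duality applied to $\alpha/\Gamma$.

\begin{lemma}
\label{lem:primal-dual}
Suppose that nonnegative numbers $(\alpha_u)_{u\in V}$ satisfy:
\begin{itemize}
    \item \emph{Approximate dual feasibility:~} $\alpha_u+\alpha_v\ge\Gamma$ for all $(u,v)\in E$;
    \item \emph{Reverse weak duality:~} $\E|M|\ge\sum_u\alpha_u$.
\end{itemize}
Then $\E|M|$ is at least $\Gamma$ times the optimum of the matching LP.
\end{lemma}

\section{Lookahead Ranking}
\label{sec:algorithm}

This section defines the algorithm and proves Theorem~\ref{thm:main}.

\subsection{Ranking Rules and Lookahead Water Levels}
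\label{subsec:lookahead}

\paragraph{Ranking Rules.}
The \emph{options} of an arriving vertex $u$ are the vertices of $N(u)$ and a symbol $\bot$, which stands for staying free and is always available.
Vertex $u$ draws a random order of its options, independently of the past, and takes the first available one.

Given positive weights $\lambda_i$ on the options with sum $1$, we obtain a random order by drawing independent exponential ranks with rates $\lambda_i$ and sorting them increasingly.
A \emph{ranking rule} is a distribution over orders that has this form or is a limit of such distributions.
For any ranking rule, let $\lambda_i$ be the probability that option $i$ comes first, and let $\lambda(A)=\sum_{v\in A}\lambda_v$.
This agrees with the weights when they are positive.
Let $\pi(i\mid A)$ be the probability that $u$ takes option $i$ when its set of free neighbors is $A$.

\begin{lemma}
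\label{lem:rule}
Every ranking rule satisfies the following, for all $A\subseteq N(u)$ and $i\in A+\bot$:
\begin{enumerate}
    \item[(a)] $\pi(i\mid A)\cdot\big(\lambda_\bot+\lambda(A)\big)=\lambda_i$, and in particular $\pi(i\mid A)\ge\lambda_i$;
    \item[(b)] $\pi(i\mid A+v)=\big(1-\pi(v\mid A+v)\big)\cdot\pi(i\mid A)$ for all $v\in N(u)\setminus A$.
\end{enumerate}
\end{lemma}

\begin{proof}
For positive weights we have $\pi(i\mid A)=\lambda_i/(\lambda_\bot+\lambda(A))$, which gives both identities.
Both are preserved under limits.
\end{proof}

\paragraph{Parameters.}
The algorithm is specified by a ratio $\Gamma$ and two continuous functions:
\begin{itemize}
    \item $f:[0,\Gamma]\to[0,1]$ is strictly increasing and concave, with $f(0)=0$ and $\beta<f(\beta)\le3\beta$ for $\beta>0$;
    \item $\rho:[1,2]\to[0,\infty)$ is nonincreasing, with $\rho(2)=0$.
\end{itemize}
We call such functions \emph{admissible}.
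They determine three further functions,
\[
    g(\beta)=1-\frac{\beta}{f(\beta)}~,\qquad
    h(\beta)=\int_0^\beta\frac{\dd t}{g(t)}~,\qquad
    r(m)=\int_m^2\rho(t)\dd t~,
\]
where $g(0)$ is defined by continuity.
Since $f$ is concave, $g$ is nonincreasing, and its values lie in $(0,\frac23]$.
Hence $h$ is strictly increasing and convex, and $h(\beta)\ge\frac32\beta$.
We extend $h^{-1}$ by $0$ below $0$ and by $\Gamma$ above $h(\Gamma)$.
We also extend $f$ with slope $1$ beyond $\Gamma$, only so that $f^{-1}$ is defined on all of $[0,1]$.

These functions have an economic meaning.
A vertex whose dual variable is $\beta$ short of $\Gamma$ charges $g(\beta)$ per unit of match.
It can therefore close this deficit using a free probability of $h(\beta)$.
A new vertex that pays this price earns $\beta$ if it is matched with probability $f(\beta)$.
Finally, $r(m)$ is the reserve held by a vertex of maturity $m$.

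\paragraph{State.}
For each vertex $v$ that has arrived, the algorithm maintains:
\begin{itemize}
    \item the probability $p_v$ that $v$ is free, so that its water level is $1-p_v$;
    \item its \emph{maturity} $m_v\in[1,2]$;
    \item its \emph{deficit} $\beta_v\in[0,\Gamma]$, which defines the dual variable $\alpha_v=\Gamma-\beta_v$.
\end{itemize}
These numbers, and the ranking rules chosen below, depend only on the graph revealed so far.
They do not depend on the realized random choices.

\paragraph{Lookahead Values.}
When $u$ arrives, the distribution of the set of free vertices is determined by the earlier rules.
Each candidate rule for $u$ therefore determines the probabilities $x_{uv}$ and their sum $x=\sum_{v\in N(u)}x_{uv}$.
Its \emph{lookahead values} are, for $v\in N(u)$,
\begin{equation}
\label{eqn:lookahead}
    p'_v=p_v-x_{uv}~,\qquad
    m'_v=\min\Big\{2,\frac{m_v}{1-\lambda_v}\Big\}~,\qquad
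    \beta'_v=\min\Big\{\beta_v,~h^{-1}\big(p'_v-r(m'_v)\big)\Big\}~,
\end{equation}
with $m'_v=2$ when $\lambda_v=1$.
For the option of staying free, set $\beta'_\bot=f^{-1}(x)$.

\begin{definition}[Balanced Rule]
The \emph{threshold} of a ranking rule is $\theta=\max_{i\in N(u)+\bot}\beta'_i$.
The rule is \emph{balanced} if $\beta'_i=\theta$ for every option $i$ with $\lambda_i>0$.
\end{definition}

This definition refers to the outcome of the rule itself, so we must show that it can be satisfied.

\begin{lemma}
\label{lem:fixed-point}
A balanced rule exists.
Its threshold satisfies $0\le\theta\le\Gamma$ and $x\le f(\theta)$.
\end{lemma}

\begin{proof}
The vector $\beta'$ is a continuous function of the distribution over orders.
For small $\varepsilon>0$, let $K_\varepsilon$ be the set of weight vectors with sum $1$ and all entries at least $\varepsilon$.
Map each $\lambda\in K_\varepsilon$ to the Euclidean projection of $\lambda+\beta'(\lambda)$ onto $K_\varepsilon$.
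This map is continuous, so it has a fixed point $\lambda$ by Brouwer's theorem.
The optimality condition for the projection says that $\lambda$ maximizes $\mu\mapsto\sum_i\mu_i\beta'_i(\lambda)$ over $K_\varepsilon$.
Hence $\beta'_i(\lambda)$ is a largest coordinate whenever $\lambda_i>\varepsilon$.

Let $\varepsilon\to0$ along a sequence on which the distributions over orders converge.
An option with positive weight in the limit eventually has weight above $\varepsilon$.
By continuity, the limit rule is balanced.

If some neighbor $v$ has $\lambda_v>0$, then $\theta=\beta'_v\in[0,\Gamma]$.
Otherwise $\lambda_\bot=1$, so $x=0$ and $\theta=\beta'_\bot=0$.
Finally, $f^{-1}(x)\le\theta$ gives $x\le f(\theta)$.
\end{proof}

Algorithm~\ref{alg:main} gives the complete procedure.
If several balanced rules exist, it selects one in a fixed deterministic way.

\begin{algorithm}[t]
\caption{Lookahead Ranking, with Dual Variables $\alpha_v=\Gamma-\beta_v$}
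\label{alg:main}
\begin{algorithmic}
    \STATE \textbf{when $u$ arrives:}
    \STATE\hspace{\algorithmicindent} choose a balanced rule, and let $\theta$ be its threshold \hspace*{\fill}(Lemma~\ref{lem:fixed-point})
    \STATE\hspace{\algorithmicindent} draw an order from the rule
    \STATE\hspace{\algorithmicindent} match $u$ to the first free neighbor that precedes $\bot$, if there is one
    \STATE\hspace{\algorithmicindent} set $(p_v,m_v,\beta_v)\gets(p'_v,m'_v,\beta'_v)$ for all $v\in N(u)$
    \STATE\hspace{\algorithmicindent} set $(p_u,m_u,\beta_u)\gets(1-x,~1,~\Gamma-\theta)$
\end{algorithmic}
\end{algorithm}

\subsection{Marginal Ranks and Their Properties}
\label{subsec:marginal}

We compare the algorithm with a run in which one free vertex is deleted.
As in~\cite{HTWZ20}, both runs use the rules computed for the original instance.
The first lemma is the familiar alternating path property, and it holds in every graph.

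\begin{lemma}[Alternating Path]
\label{lem:alternating}
Suppose that the free sets of two runs differ in at most one vertex.
If both runs process the next arrival with the same order, then their new free sets differ in at most one vertex.
\end{lemma}

\begin{proof}
Equal sets remain equal, so let the free sets be $B+w$ and $B$, and let $u$ arrive.
If $u$ does not take $w$ in the first run, it takes the same option in both runs.
Otherwise the first free set becomes $B$.
The second becomes either $B+u$ or $B-w'$ for some $w'\in B$.
\end{proof}

Ranks are redrawn at every arrival.
Nevertheless, the fate of any one vertex can be described by a single uniform rank $y$ and a \emph{marginal rank} $\tau$.

\begin{lemma}[Marginal Rank]
\label{lem:marginal}
Fix a vertex $v$ and any moment after $v$ has been processed.
There are random sets $F$ and $\Phi\not\ni v$, a random number $\tau\in[1-\frac1{m_v},1]$, and a uniform $y\in(0,1]$ independent of $(\Phi,\tau)$, such that:
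\begin{itemize}
    \item $F$ is distributed as the free set of the algorithm at that moment;
    \item if $y>\tau$, then $F=\Phi+v$;
    \item if $y\le\tau$, then $v\notin F$ and $|F\triangle\Phi|\le1$.
\end{itemize}
\end{lemma}

\begin{proof}
Draw $y$ independently of all orders, and run the algorithm until $v$ has been processed.
If $v$ is matched on arrival, continue the run normally and set $\Phi=F$ and $\tau=1$.

Otherwise, let $u_1,\dots,u_k$ be the subsequent arrivals up to the given moment, with orders $\sigma_1,\dots,\sigma_k$.
A \emph{shadow run} deletes $v$ and processes these arrivals with these orders.
Let $\Phi_0$ be its initial free set and $\Phi_j$ its free set after $u_j$.
Let $q_j$ be the probability that the rule of $u_j$ takes $v$ from the free set $\Phi_{j-1}+v$; this is $0$ if $v\notin N(u_j)$.
Define
\[
    \tau_0=0~,\qquad \tau_j=1-\prod_{i\le j}(1-q_i)~,\qquad \Phi=\Phi_k~,\qquad \tau=\tau_k~.
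\]
None of these depends on $y$.
By Lemma~\ref{lem:rule}(a), $q_j$ is at least the weight $\lambda_v^{(j)}$ that $u_j$ gives to $v$, taken to be $0$ if they are not adjacent.
The update of $m_v$ in Eqn.~\eqref{eqn:lookahead} then gives $1-\tau\le\prod_j\big(1-\lambda_v^{(j)}\big)\le1/m_v$.

The \emph{real run}, whose final free set is $F$, handles $u_j$ as follows.
\begin{enumerate}
    \item If $y>\tau_j$, then $u_j$ takes the same option as in the shadow run.
    \item If $\tau_{j-1}<y\le\tau_j$, then $u_j$ takes $v$.
    \item If $y\le\tau_{j-1}$, then $u_j$ takes the first option of $\sigma_j$ that is available in the real run.
\end{enumerate}

We check that this run has the right distribution.
Condition on all orders drawn before $\sigma_j$ and on which of the three cases occurred in each earlier step.
This determines the real free set, as well as $\Phi_{j-1}$, $\tau_{j-1}$ and $\tau_j$.
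The order $\sigma_j$ keeps its distribution and remains independent of $y$.
If $v$ is already matched, the third case applies, and the step is that of the algorithm.
If $v$ is still free, the real free set is $\Phi_{j-1}+v$, and $y$ is uniform on $(\tau_{j-1},1]$.
Then $u_j$ takes $v$ with probability $q_j$, and takes any other option with $1-q_j$ times its probability in the shadow run.
These are the correct probabilities by Lemma~\ref{lem:rule}(b).

If $y>\tau$, only the first case occurs, so $F=\Phi+v$.
Otherwise the second case occurs at some step $j$, after which the real free set is $\Phi_{j-1}$.
This set differs from $\Phi_j$ in exactly one vertex.
Both runs use the same orders from then on, so Lemma~\ref{lem:alternating} gives $|F\triangle\Phi|\le1$.
\end{proof}

It follows that a mature vertex cannot be perfectly correlated with two other vertices at once.

\begin{lemma}
\label{lem:binding}
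At any moment, for any set $T$ of arrived vertices and any $v\in T$, the free set $F$ satisfies
\[
    \Pr\big[v\notin F,~F\cap T\neq\emptyset\big]\;\ge\;(m_v-1)\cdot\Pr\big[v\in F,~|F\cap T|\ge3\big]~.
\]
\end{lemma}

\begin{proof}
Use Lemma~\ref{lem:marginal}, and let $I$ be the indicator of $|\Phi\cap T|\ge2$.
The probability on the right equals $\E[(1-\tau)I]$.
If $I=1$ and $y\le\tau$, then $v\notin F$ and at least one vertex of $\Phi\cap T$ belongs to $F$.
So the probability on the left is at least $\E[\tau I]$.
Finally, $m_v(1-\tau)\le1$ is equivalent to $\tau\ge(m_v-1)(1-\tau)$.
\end{proof}

\subsection{Analysis of Lookahead Ranking}
\label{subsec:analysis}

Lemma~\ref{lem:binding} says nothing about outcomes with only one or two free neighbors.
In those outcomes, however, the current decision removes a large part of the free weight.
The next lemma shows that the lookahead values account for this without any error term.

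\begin{lemma}
\label{lem:capacity}
Suppose that the rule of $u$ has $\lambda_\bot=0$, and let $T=\{v\in N(u):\lambda_v>0\}$.
Then
\[
    \sum_{v\in T}x_{uv}\;\ge\;\sum_{v\in T}\lambda_v\,m'_v\,p'_v~.
\]
\end{lemma}

\begin{proof}
Let $A$ be the set of free vertices of $T$ when $u$ arrives.
If $A\neq\emptyset$, then by Lemma~\ref{lem:rule}(a), $u$ takes each $v\in A$ with probability $\lambda_v/\lambda(A)$.
Using $\lambda(T)=1$ and then Lemma~\ref{lem:binding}, we get
\begin{align}
    \sum_{v\in T}x_{uv}=\Pr[A\neq\emptyset]
    &=\sum_{v\in T}\lambda_v\Big(\Pr[v\in A]+\Pr[v\notin A,~A\neq\emptyset]\Big)\notag\\
    &\ge\E\Big[\sum_{v\in A}\lambda_v\Big(1+(m_v-1)\cdot\one\big[|A|\ge3\big]\Big)\Big]~.
    \label{eqn:capacity-left}
\end{align}
On the other hand, the definition of $p'_v$ gives
\begin{equation}
    \label{eqn:capacity-right}
    \sum_{v\in T}\lambda_v\,m'_v\,p'_v=\E\Big[\sum_{v\in A}\lambda_v\,m'_v\Big(1-\frac{\lambda_v}{\lambda(A)}\Big)\Big]~.
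\end{equation}
We compare the sums inside the two expectations for every $A$.
\begin{itemize}
    \item If $|A|\le1$, the sum in Eqn.~\eqref{eqn:capacity-right} is $0$.
    \item If $A=\{v,w\}$, then $m'_v,m'_w\le2$ bounds that sum by $\frac{4\lambda_v\lambda_w}{\lambda_v+\lambda_w}\le\lambda_v+\lambda_w$.
    \item If $|A|\ge3$, then $m'_v\big(1-\lambda_v/\lambda(A)\big)\le m'_v(1-\lambda_v)\le m_v$ for every $v\in A$.
\end{itemize}
In each case, the sum in Eqn.~\eqref{eqn:capacity-right} is at most the sum in Eqn.~\eqref{eqn:capacity-left}.
\end{proof}

\paragraph{Sufficient Conditions.}
The remaining analysis uses two inequalities, for all $\beta\in[0,\Gamma]$ and $m\in[1,2]$:
\begin{align}
    f(\beta)+h(\Gamma-\beta)+r(1)&\le1~;\label{eqn:arrival}\\
    \big(1-g(\beta)\big)\big(h(\beta)+r(m)\big)+g(\beta)\rho(m)&\ge\frac{\beta}{m}~.\label{eqn:shortfall}
\end{align}
The first leaves a new vertex enough free probability for both its deficit and its reserve.
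The second makes the released reserve cover any shortfall.

\begin{lemma}
\label{lem:invariant}
If Eqn.~\eqref{eqn:arrival} holds, then after every arrival, each vertex $v$ with $\beta_v>0$ satisfies
\[
    p_v\ge h(\beta_v)+r(m_v)~.
\]
\end{lemma}

\begin{proof}
For an updated neighbor, this follows from $0<\beta'_v\le h^{-1}(p'_v-r(m'_v))$.
For the new vertex $u$, Lemma~\ref{lem:fixed-point} and Eqn.~\eqref{eqn:arrival} give $p_u\ge1-f(\theta)\ge h(\Gamma-\theta)+r(1)$.
The state of every other vertex is unchanged.
\end{proof}

When $u$ arrives, the expected size of the matching increases by $x$.
The dual objective increases by $\alpha_u=\theta$ plus the decrease in the deficits of the neighbors.
We now show that the first increase pays for the second.

\begin{lemma}
\label{lem:gain}
If Eqns.~\eqref{eqn:arrival} and~\eqref{eqn:shortfall} hold, then at every arrival,
\[
    x\;\ge\;\theta+\sum_{v\in N(u)}(\beta_v-\beta'_v)~.
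\]
\end{lemma}

\begin{proof}
For $v\in N(u)$, let $s_v=x_{uv}-(\beta_v-\beta'_v)$ be the share left to $u$, and let $\delta_v=r(m_v)-r(m'_v)\ge0$ be the released reserve.
We must show that $\sum_v s_v\ge\theta$.

Suppose that $\beta'_v<\beta_v$.
Then $\beta_v>0$, so $h(\beta_v)\le p_v-r(m_v)$ by Lemma~\ref{lem:invariant}.
Also $\beta'_v=h^{-1}(p'_v-r(m'_v))<\Gamma$, so $h(\beta'_v)\ge p'_v-r(m'_v)$.
By the convexity of $h$,
\[
    \frac{\beta_v-\beta'_v}{g(\beta'_v)}\le h(\beta_v)-h(\beta'_v)\le x_{uv}-\delta_v~.
\]
If instead $\beta'_v=\beta_v$, then $s_v=x_{uv}$.
In both situations,
\begin{equation}
    \label{eqn:share}
    s_v\;\ge\;\big(1-g(\beta'_v)\big)\,x_{uv}+g(\beta'_v)\min\{x_{uv},\delta_v\}\;\ge\;0~.
\end{equation}
This proves the lemma when $\theta=0$, so assume $\theta>0$.
Let $T=\{v\in N(u):\lambda_v>0\}$.
Since the rule is balanced, $\beta'_v=\theta$ for all $v\in T$.

\paragraph{Case 1: $\lambda_\bot>0$.}
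Here $\beta'_\bot=\theta$, which means $x=f(\theta)$.
By Lemma~\ref{lem:rule}(a), $x_{uv}=0$ for all $v\notin T$.
Hence Eqn.~\eqref{eqn:share} gives $\sum_v s_v\ge(1-g(\theta))f(\theta)=\theta$.

\paragraph{Case 2: $\lambda_\bot=0$.}
For $v\in T$, Lemma~\ref{lem:rule}(a) gives $x_{uv}\ge\lambda_vp_v\ge\lambda_vp'_v$.
Since $\rho$ is nonincreasing,
\[
    \delta_v\ge(m'_v-m_v)\,\rho(m'_v)=\lambda_v\,m'_v\,\rho(m'_v)~.
\]
The equality holds because $m_v=(1-\lambda_v)m'_v$ when $m'_v<2$, and $\rho(m'_v)=0$ otherwise.
Combining these bounds with Eqn.~\eqref{eqn:share} and Lemma~\ref{lem:capacity},
\[
    \sum_v s_v\;\ge\;\sum_{v\in T}\lambda_v\Big[\big(1-g(\theta)\big)\,m'_v\,p'_v+g(\theta)\min\big\{p'_v,~m'_v\,\rho(m'_v)\big\}\Big]~.
\]
By Lemma~\ref{lem:invariant}, $p'_v\ge h(\theta)+r(m'_v)$ for $v\in T$.
If the minimum equals $p'_v$, the bracket is at least $p'_v\ge h(\theta)\ge\theta$.
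Otherwise the bracket is at least $\theta$ by Eqn.~\eqref{eqn:shortfall}, applied with $\beta=\theta$ and $m=m'_v$.
Since $\lambda(T)=1$, we get $\sum_v s_v\ge\theta$.
\end{proof}

\paragraph{Why a Reserve Is Needed.}
Suppose that $\rho\equiv0$, and write $D=h^{-1}$.
Then Eqn.~\eqref{eqn:shortfall} at $m=1$ reads $(zD(z))'\le z$, so $D(z)\le z/2$.
Eqn.~\eqref{eqn:arrival} at $\beta=0$ then forces $\Gamma\le\frac12$.
A small reserve is enough to remove this barrier.
We prove the following lemma in Appendix~\ref{sec:functions} using explicit piecewise linear functions.

\begin{lemma}
\label{lem:functions}
For $\Gamma=0.51$, there are admissible functions $f$ and $\rho$ that satisfy Eqns.~\eqref{eqn:arrival} and~\eqref{eqn:shortfall}.
\end{lemma}

\begin{theorem}[Theorem~\ref{thm:main} Restated]
With the functions of Lemma~\ref{lem:functions}, the expected size of the matching of Lookahead Ranking is at least $0.51$ times the optimum of the matching LP, for every graph and every arrival order.
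\end{theorem}

\begin{proof}
The dual variables $\alpha_v=\Gamma-\beta_v$ are nonnegative, and they never decrease by Eqn.~\eqref{eqn:lookahead}.
Consider an edge $(u,v)$ in which $u$ arrives later.
Immediately after that arrival,
\[
    \alpha_u+\alpha_v=\theta+\Gamma-\beta'_v\ge\Gamma~.
\]
Thus approximate dual feasibility holds at the end.
Summing Lemma~\ref{lem:gain} over all arrivals gives reverse weak duality.
The theorem follows from Lemma~\ref{lem:primal-dual}.
\end{proof}

\section{Future Directions}

\paragraph{Integral vs.\ Fractional Algorithms.}
It remains open whether an integral algorithm can attain the fractional ratio of approximately $0.526$.
Our analysis loses in two places.
It starts every vertex at maturity $1$, which ignores the randomness of its own decision on arrival.
It also caps maturity at $2$, because two neighbors may be perfectly correlated.
A tight analysis along these lines would have to address both.

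\paragraph{Efficient Implementation.}
Huang et al.~\cite{HTWZ20} approximate their lookahead water levels in polynomial time by sampling.
It would be useful to have a similar procedure for approximately balanced rules.

\appendix

\section{An Explicit Solution to the Differential Inequalities}
\label{sec:functions}

This appendix proves Lemma~\ref{lem:functions}.
Let $\Gamma=0.51$ and $f(\beta)=2\beta+\xi(\beta)$, where $\xi$ linearly interpolates the following values.
\[
\begin{array}{c|cccccc}
    \beta & 0 & 0.03 & 0.18 & 0.30 & 0.42 & 0.51\\\hline
    \xi(\beta) & 0 & 0.03 & 0.03 & 0.021 & 0 & -0.035
\end{array}
\]
The slopes of $\xi$ are $1$, $0$, $-0.075$, $-0.175$ and $-\frac{7}{18}$.
Let $\rho$ linearly interpolate the values in the next table.
The last row is obtained by integration.
\[
\begin{array}{c|ccccc}
    m & 1 & 1.1 & 1.25 & 1.5 & 2\\\hline
    \rho(m)/0.03 & 2.68 & 1.22 & 0.58 & 0.26 & 0\\
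    r(m)/0.03 & 0.5 & 0.305 & 0.17 & 0.065 & 0
\end{array}
\]
Both functions are admissible, and $r(1)=0.015$.

Since $1/g(t)=2-\xi(t)/(t+\xi(t))$, we have
\[
    h(\beta)=2\beta-J(\beta)~,\qquad\text{where}\quad J(\beta)=\int_0^\beta\frac{\xi(t)}{t+\xi(t)}\dd t~.
\]
The function $J$ is concave because $h$ is convex.
Define
\[
    L(\beta)=0.015+0.03\ln\frac{\beta+0.03}{0.06}~.
\]
Then $J(\beta)=\beta/2$ on $[0,0.03]$ and $J=L$ on $[0.03,0.18]$.
Since $\xi\le0.03$, we also have $J\le L$ on $[0.18,0.51]$.

\subsection{Verifying Eqn.~\eqref{eqn:arrival}}

The inequality is equivalent to
\begin{equation}
    \label{eqn:arrival-explicit}
    \xi(\beta)+0.035\le J(0.51-\beta)~.
\end{equation}
The right side is concave in $\beta$, so it suffices to check the six breakpoints of $\xi$.

Directly, $J(0.09)=0.015+0.03\ln2\ge0.0357$ and $J(0.18)=0.015+0.03\ln3.5\ge0.0525$.
On each later piece, $t+\xi(t)=a+bt$ for some $a,b>0$.
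The integrand $1-t/(a+bt)$ is therefore convex on that piece, and the midpoint rule bounds its integral from below.
This gives the following bounds.
\[
\begin{array}{c|c|c|c}
    [s,t] & \text{integrand at midpoint} & J(t)-J(s)\ge & J(t)\ge\\\hline
    {[0.18,0.21]} & 0.028875/0.223875 & 0.0038 & 0.0563\\
    {[0.18,0.30]} & 0.0255/0.2655 & 0.0115 & 0.0640\\
    {[0.30,0.33]} & 0.018375/0.333375 & 0.0016 & 0.0656\\
    {[0.30,0.42]} & 0.0105/0.3705 & 0.0034 & 0.0674\\
    {[0.42,0.48]} & -7/263 & -0.0016 & 0.0658\\
    {[0.42,0.51]} & -7/179 & -0.0036 & 0.0638
\end{array}
\]
Eqn.~\eqref{eqn:arrival-explicit} now holds at every breakpoint:
\[
\begin{array}{c|cccccc}
    \beta & 0 & 0.03 & 0.18 & 0.30 & 0.42 & 0.51\\\hline
    \xi(\beta)+0.035 & 0.035 & 0.065 & 0.065 & 0.056 & 0.035 & 0\\
    J(0.51-\beta)\ge & 0.0638 & 0.0658 & 0.0656 & 0.0563 & 0.0357 & 0
\end{array}
\]

\subsection{Verifying Eqn.~\eqref{eqn:shortfall}}

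The inequality is trivial at $\beta=0$.
For $\beta>0$, dividing by $1-g(\beta)=\beta/f(\beta)$ turns it into
\[
    \frac{f(\beta)}{m}-h(\beta)-\rho(m)\Big(1+\frac{\xi(\beta)}{\beta}\Big)\le r(m)~.
\]
For a breakpoint $m$ of $\rho$, let $m^+$ be the next breakpoint, with $2^+=2$.
We will show, for every breakpoint $m$ and every $\beta>0$, that
\begin{equation}
    \label{eqn:shortfall-explicit}
    \frac{f(\beta)}{m}-h(\beta)-\rho(m)\Big(1+\frac{\xi(\beta)}{\beta}\Big)\le r(m^+)~.
\end{equation}
This suffices.
Indeed, the left side is convex in $m$ between consecutive breakpoints $m_1<m_2$.
It is at most $r(m_2)$ at both ends, and $r\ge r(m_2)$ on the whole interval.

\paragraph{The Breakpoint $m=2$.}
Here Eqn.~\eqref{eqn:shortfall-explicit} follows from $f(\beta)/2\le\frac32\beta\le h(\beta)$.

\paragraph{The Breakpoint $m=1$.}
We need
\[
    \xi(\beta)\Big(1-\frac{0.0804}{\beta}\Big)+J(\beta)\le0.08955~.
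\]
If $\xi(\beta)<0$, then $\beta>0.42$ and the left side is at most $L(0.51)<0.081$.
If $\beta\le0.03$, the left side is at most $0.045$.
Otherwise it is at most $\xi(\beta)+L(\beta)$.
This concave function is maximized at $\beta=0.3$, because $L'(0.3)=\frac1{11}$ lies between $0.075$ and $0.175$.
Its value there is $0.036+0.03\ln5.5<0.0872$.

\paragraph{The Breakpoints $m\in\{1.1,1.25,1.5\}$.}
On $(0,0.03]$, the left side of Eqn.~\eqref{eqn:shortfall-explicit} equals $(\frac3m-\frac32)\beta-2\rho(m)$, which is increasing.
So we may assume $\beta\ge0.03$.
Replacing $J$ by $L$ can only increase the left side.
The same is true of then replacing $\xi(\beta)$ by $0.03$: the two differ only for $\beta>0.18$, where the coefficient $\frac1m-\frac{\rho(m)}{\beta}$ of $\xi(\beta)$ is positive.

Put $t=\beta/0.03$, $\hat\rho=\rho(m)/0.03$ and $\hat r=r(m^+)/0.03$.
It remains to show that
\[
    \frac{2t+1}{m}-2t+\frac12+\ln\frac{t+1}{2}-\hat\rho\Big(1+\frac1t\Big)-\hat r\le0~.
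\]
For any $c>0$ we have $\ln\frac{t+1}{2}\le\ln c-1+\frac{t+1}{2c}$.
Hence the left side is at most $C-at-\hat\rho/t$, where
\[
    a=2-\frac2m-\frac1{2c}~,\qquad C=\frac1m-\frac12+\ln c+\frac1{2c}-\hat\rho-\hat r~.
\]
When $a>0$, the AM--GM inequality bounds this by $C-2\sqrt{a\hat\rho}$.
The following choices of $c$ make that bound negative.
\[
\begin{array}{c|cc|cc|cc}
    m & \hat\rho & \hat r & c & a & C\le & 2\sqrt{a\hat\rho}\ge\\\hline
    1.1 & 1.22 & 0.17 & 7/2 & 3/77 & 0.415 & 0.436\\
    1.25 & 0.58 & 0.065 & 5/3 & 1/10 & 0.466 & 0.481\\
    1.5 & 0.26 & 0 & 1 & 1/6 & 0.407 & 0.416
\end{array}
\]
This proves Eqn.~\eqref{eqn:shortfall} and completes the proof of Lemma~\ref{lem:functions}. \qed

\end{document}
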